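\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\ep{\varepsilon}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\lr{\leftrightarrow}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}

\begin{document}

\title{Aizenman's conjecture on the number of spanning clusters
for critical percolation on $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study critical bond percolation on $\Z^3$. Aizenman (1997) proved that a
planar box is spanned by $k$ distinct critical clusters with probability
$\exp(-\Theta(k^2))$. For dimensions $d=3,4,5$ he conjectured the same law with
$k^{d/(d-1)}$ in place of $k^2$.

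Starting from recent one-arm and two-point estimates of Guo, Li and Zeng and an
inequality of Feng, we prove the conjecture for $d=3$, uniformly in the size of
the box and for all possible $k$. We also show that the $k$-arms exponents are
finite and of order $k^{3/2}$. For a general domain made of cubes, the probability
that $k$ clusters join two given parts of it is, for large $k$,
$\exp(-\Theta(k^{3/2}/\sqrt{\capa}\,))$, where $\capa$ is the conformal capacity
and the implicit constants do not depend on the shape.
\end{abstract}
{\it Key words and phrases:} Critical percolation, spanning clusters,
arm exponents, conformal capacity.\\
{\it AMS subject classifications.} Primary 60K35; secondary 82B43.

\section{Introduction and main results}

Let $\P$ be the law of Bernoulli bond percolation on $\Z^3$ at its critical
parameter $p_c$: the edges are independent, and each is open with probability
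$p_c$. We write $|z|$ for the maximum norm and $\|z\|$ for the Euclidean norm.
Distances and diameters refer to the maximum norm. For $z\in\R^3$ let
$\Lambda(z;r)=\{y\in\Z^3:|y-z|\le r\}$. Let $\Lambda(r)=\Lambda(0;r)$ and
$\partial\Lambda(r)=\{y\in\Z^3:|y|=r\}$. The letters $c$ and $C$ denote positive
absolute constants, whose values may change from line to line.

For a finite set $D\subset\Z^3$ and disjoint sets $A,B\subset D$, define
\begin{itemize}
\item $N=N(D;A,B)$, the number of open clusters of the configuration restricted
to $D$ which meet both $A$ and $B$;
\item $\Phi=\Phi(D;A,B)$, the maximal number of edge-disjoint open paths in $D$
from $A$ to $B$.
\end{itemize}
Clearly $N\le\Phi$. If $D$ is a box and $A,B$ are opposite faces, the clusters
counted by $N$ are called {\it spanning clusters}.

\smallskip
Unlike the infinite cluster, the spanning cluster at criticality need not be
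unique. Aizenman \cite{A97} showed that in two dimensions $\P(N\ge k)$ lies
between $e^{-Ck^2}$ and $e^{-ck^2}$ for all large squares. Cardy \cite{C98}
predicted the constant in the exponent, and Smirnov and Werner \cite{SW01}
computed the corresponding arm exponents on the triangular lattice.

For $d=3,4,5$ Aizenman proposed that $-\log\P(N\ge k)$ is of order
$k^{d/(d-1)}$. Shchur and Rostunov \cite{SR02} confirmed this numerically.
Rigorous results have been much weaker. It was shown in \cite{A97} that, in every
dimension, sufficiently flat boxes have more than one spanning cluster with
probability bounded away from zero. Van den Berg and van Engelenburg \cite{BE20}
obtained, for site percolation, such a bound for two clusters crossing an annulus,
along a sequence of scales with bounded ratios. They deduced that the two-arms
exponent is finite. In the other direction, the recent estimates of Guo, Li and
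Zeng \cite{GLZ26} for $d=3$ give $\P(N\ge k)\le e^{-ck}$ when combined with the
BK inequality. We know of no earlier proof of either half of the conjecture in
any of the three dimensions.

\medskip
Our first result settles the case $d=3$.

\begin{thm}\label{t-box}
Let $n\ge2$ and $L\ge1$ be integers. Let
$D=\{0,\dots,Ln-1\}\times\{0,\dots,n-1\}^2$, and let $A$ and $B$ be its faces
$\{z_1=0\}$ and $\{z_1=Ln-1\}$. For all $1\le k\le n^2$,
\[
\exp(-CLk^{3/2})\le\P(N=k)\le\P(N\ge k)\le\P(\Phi\ge k)\le\exp(-cLk^{3/2}).
\]
\end{thm}

Since $\Phi\le n^2$, this covers all possible values of $k\geq 1$. The second
result concerns annuli.

\begin{thm}\label{t-ann}
Let $k\ge1$, $r\ge C\sqrt k$ and $R\ge2r$ be integers. Let $D=\Lambda(R)$,
$A=\Lambda(r)$ and $B=\partial\Lambda(R)$. Then
\[
(r/R)^{Ck^{3/2}}\le\P(N=k)\le\P(\Phi\ge k)\le(r/R)^{ck^{3/2}}.
\]
\end{thm}

Thus the upper and lower exponents for $k$ distinct clusters, and those for $k$
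disjoint open arms, all lie between $ck^{3/2}$ and $Ck^{3/2}$. The same power
appears in the prediction of \cite{HORW15} for scaling dimensions at large charge
in three-dimensional conformal field theories.

The factors $L$ and $\log(R/r)$ in these theorems are instances of one conformally
invariant quantity. Let $G\subset\Z^3$ be finite and connected, and let
$E,F\subset G$ be non-empty sets at distance at least $2$ from each other.
Write $I_x=x+[0,1]^3$, and let $\Omega$ be the interior of $\bigcup_{x\in G}I_x$.
The {\it conformal capacity} is
\[
\capa=\inf_v\int_\Omega\|\nabla v\|^3,
\]
where $v$ ranges over the locally Lipschitz functions on $\Omega$ which equal $0$
on $\Omega\cap I_x$ for $x\in E$, and $1$ on $\Omega\cap I_x$ for $x\in F$.
For $S\subset G$, let $S_n=\Z^3\cap\bigcup_{x\in S}n(x+[0,1)^3)$.

\begin{thm}\label{t-cap}
For all $G,E,F$ as above and all integers $k\ge1$ and $n\ge C\sqrt k$, the
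variables $N=N(G_n;E_n,F_n)$ and $\Phi=\Phi(G_n;E_n,F_n)$ satisfy
\[
\exp\Big(-C|G|-\frac{Ck^{3/2}}{\sqrt{\capa}}\Big)\le\P(N=k)\le\P(\Phi\ge k)\le
\exp\Big(C|G|-\frac{ck^{3/2}}{\sqrt{\capa}}\Big).
\]
The constants do not depend on $G$, $E$ or $F$.
\end{thm}

Here $|G|$ is the number of points of $G$, which is negligible as $k\to\infty$.
So the rate of decay in $k$ is conformally invariant up to a universal factor.

\medskip
Apart from the FKG and BK inequalities (see \cite{G99}), we use two results on
percolation. For integers $0\le r\le R$ let
\[
\pi(r)=\P(0\lr\partial\Lambda(r)),\qquad
W(r,R)=\P(\Lambda(r)\lr\partial\Lambda(R)).
\]

\begin{lem}[part of Theorem 1.1 in \cite{GLZ26}]\label{l-glz}
There are constants $0<b\le a<1$ and $K_0\geq 1$ such that, for all
$1\le r\le R$ and all $x\in\Z^3\setminus\{0\}$,
\begin{gather}
\pi(r)\le C(R/r)^a\,\pi(R),\qquad W(r,R)\le C\,\pi(R)/\pi(r),\label{e-arm}\\
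W(r,R)\le C(r/R)^b,\label{e-decay}\\
\P\big(0\lr x\text{ in }\Lambda(K_0|x|)\big)\ge c\,\pi(|x|)^2.\label{e-two}
\end{gather}
\end{lem}

\begin{lem}[Theorem 2 in \cite{F26}]\label{l-feng}
For independent bond percolation on a finite graph, possibly with parallel edges,
let $o$ be a vertex and let $S,T$ be sets of vertices with $o\notin S$ and
$P(o\lr S)>0$. Then
\[
P(o\not\lr T\mid o\lr S)\le\max_\gamma P(\gamma\not\lr T)^{1/3}.
\]
The maximum is over the deterministic self-avoiding paths $\gamma$ which start at
$o$ and end at their first visit to $S$, each regarded as a set of vertices.
\end{lem}

Both lemmas come from recent preprints, and we use them as stated there. The proof
of Lemma \ref{l-glz} in \cite{GLZ26} quotes an annulus estimate from a companion
paper, listed there as in preparation. Our theorems inherit that dependence.

\medskip
All three theorems follow from one proposition, which says that the cost of $k$
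crossings is measured by counting cells whose size is the local distance between
the crossings. We first define these cells.

Fix an integer $n\ge1$. A {\it dyadic cube} is a set $2^jn(x+[0,1)^3)$ with
$j\in\Z$ and $x\in\Z^3$. We write $\ell(Q)$ for the side length of a cube $Q$.
A {\it size function} is a function $s:\R^3\to[s_0,\infty)$ with
$|s(y)-s(z)|\le|y-z|$, where $s_0$ is a large absolute constant fixed in
Section \ref{s-prop}. The {\it cells} of $s$ are the maximal dyadic cubes $Q$ with
$\ell(Q)\le\inf_Qs$. As in a Whitney decomposition, they partition $\R^3$.
The parent of a cell $Q$ contains a point where $s<2\ell(Q)$, so
\begin{equation}\label{e-cell}
\ell(Q)\le s\le4\ell(Q)\quad\text{on the closure of }Q.
\end{equation}
Consequently every family $\cC$ of cells satisfies
\begin{equation}\label{e-count}
|\cC|\le64\int_{\bigcup\cC}s(z)^{-3}\,dz.
\end{equation}
Let $Q^+$ be the set of points within distance $\ell(Q)/8$ of $Q$. Two cells are
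{\it adjacent} if their boundaries share a square. This square is then a face of
the smaller cell. A {\it chain} is a finite sequence of distinct cells, each
adjacent to the next. Given $(D;A,B)$, a chain is called {\it crossing} if every
lattice path which runs from its first cell to its last cell, within the union of
its cells, has a subpath in $D$ from $A$ to $B$.

\begin{prop}\label{p-main}
Let $s$ be a size function and $\cC$ a finite family of its cells which covers
$D$. Assume that
\begin{equation}\label{e-sep}
\text{there is no $Q\in\cC$ such that $Q^+$ meets both $A$ and $B$.}
\end{equation}
\begin{itemize}
\item[(a)] Let $T>0$ and let $\varphi:D\to\R$ satisfy $\varphi\le0$ on $A$ and
$\varphi\ge T$ on $B$. Suppose that $|\varphi(y)-\varphi(z)|\le1$ whenever $y$ and
$z$ are neighbours or lie in the same cell. Then, for all $k\ge1$,
\[
\P(\Phi\ge k)\le\exp(|\cC|-ckT).
\]
\item[(b)] If $\cC$ contains $k$ pairwise disjoint crossing chains, then
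\[
\P(N=k)\ge\exp(-C|\cC|).
\]
\end{itemize}
\end{prop}

Working at the scale of the distance between crossings is the idea behind
Aizenman's planar bounds and his conjecture. The use of closed barriers to keep
open crossings in distinct clusters is found in \cite{A97} and in
\cite[Section 2.1]{BE20}. In three dimensions one must also force an open path to
follow a prescribed thin tube, at a constant cost per cell. This is where
Lemma \ref{l-feng} is needed.

We will find disjoint chains by means of flows.

\begin{obs}\label{o-flow}
Let $\cC$ be a finite family of cells and let $\cA,\cB\subset\cC$ be disjoint.
Let $g$ be an antisymmetric function on pairs of adjacent cells of $\cC$, with
zero divergence outside $\cA\cup\cB$ and net flow $k$ out of $\cA$. If
$\sum_{Q'}|g(Q,Q')|\le1$ for each $Q$, then $\cC$ contains $k$ pairwise disjoint
chains from $\cA$ to $\cB$.
\end{obs}

Indeed, decompose $g$ into paths and cycles without cancellation. The paths from
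$\cA$ to $\cB$ have total weight at least $k$, and those visiting a given cell
have total weight at most $1$. So at least $k$ cells are needed to meet all chains
from $\cA$ to $\cB$, and Menger's theorem applies.

Proposition \ref{p-main} is proved in Section \ref{s-prop}. We deduce the first
two theorems from it here, and the third in Section \ref{s-cap}.

\medskip\noindent
{\it Proof of Theorem \ref{t-box} from Proposition \ref{p-main}.}\\
Take $s\equiv n/t$, where $t\ge2$ is a power of $2$ and $n/t\ge s_0$. All cells
have side $n/t$, exactly $Lt^3$ of them meet $D$, and \eqref{e-sep} holds.

For the upper bound, let $\theta\le1/s_0$ be a small constant. If
$\theta\sqrt k\ge2$, choose $t\in(\theta\sqrt k/2,\theta\sqrt k]$. This is allowed
because $k\le n^2$. Part (a), with $\varphi(z)=tz_1/n$ and $T=tL/2$, gives
\[
\P(\Phi\ge k)\le\exp\big(Lt(t^2-ck/2)\big),
\]
which is the required bound if $\theta$ is small enough. If $\theta\sqrt k<2$,
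then $k$ is bounded. An open path from $A$ to $B$ crosses each of $L$ disjoint
cubes of side $n$. By Lemma \ref{l-barrier} below and independence, this has
probability at most $(1-c)^L$, which suffices.

For the lower bound, choose a power of two $t\in[2\sqrt k,4\sqrt k)$. Suppose
first that $n/t\ge s_0$. The cells meeting $D$ form $t^2\ge k$ rows in the first
coordinate direction. Extend $k$ of these rows by one cell at each end. This gives
$k$ disjoint crossing chains, and part (b) applies with $|\cC|=Lt^3+2k$.
If instead $n/t<s_0$, open $k$ straight lines from $A$ to $B$ and close all other
edges in $D$. This configuration has $N=k$, and its probability is at least
$\exp(-CLn^3)$. Since now $n\le4s_0\sqrt k$, the bound follows. \qed

\medskip\noindent
{\it Proof of Theorem \ref{t-ann} from Proposition \ref{p-main}.}\\
Take $n=1$ and $s(z)=\max(|z|,r)/t$, where $10\le t\le10\sqrt k$. This is a size
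function when $r\ge10s_0\sqrt k$. Let $\cC$ consist of the cells which meet
$[-2R,2R]^3$. They have side at most $R/5$, so \eqref{e-count} gives
\[
|\cC|\le Ct^3\log(R/r).
\]
If $Q^+$ meets $\Lambda(r)$, then $\ell(Q)\le(r+\ell(Q)/8)/10$, so $Q^+$ has
diameter less than $r$. Hence \eqref{e-sep} holds.

The function $\varphi=t\log(ts/r)$ satisfies
$|\varphi(y)-\varphi(z)|\le|y-z|/\min(s(y),s(z))$. So part (a) applies with
$T=t\log(R/r)$. Taking $t=\theta\sqrt k$, with $\theta$ a small constant, gives
the upper bound whenever $\theta\sqrt k\ge10$. For the finitely many other $k$ it
is enough that $W(r,R)\le(r/R)^c$. This follows from \eqref{e-decay} when $R/r$ is
large, and from Lemma \ref{l-barrier} otherwise.

For the lower bound take $t=10\sqrt k$. Let $\cA$ and $\cB$ consist of the cells
of $\cC$ which meet $\{|z|\le r/2\}$ and $\{|z|\ge3R/2\}$, respectively. The
former lie in $\{|z|<r\}$ and the latter in $\{|z|>R\}$, so every chain from $\cA$
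to $\cB$ is crossing. Let $g(Q,Q')$ be the flux from $Q$ to $Q'$ of the field
\[
J(z)=\frac{kz}{\omega\|z\|^3},
\]
where $\omega>12$ is the area of the unit sphere, except that $g(Q,Q')=0$ when
both cells are in $\cA$. By the divergence theorem, $g$ has zero divergence
outside $\cA\cup\cB$ and net flow $k$ out of $\cA$. Every face which contributes
to $g$ lies in $\{|z|\ge r/2\}$, where $\|z\|\ge ts(z)/2$. By \eqref{e-cell},
\[
\sum_{Q'}|g(Q,Q')|\le6\ell(Q)^2\,\frac{4k}{\omega t^2\ell(Q)^2}<1.
\]
Observation \ref{o-flow} and part (b) now give the lower bound. \qed

\medskip\noindent
{\bf Remark:} We determine the order of $\log\P(N\ge k)$, but do not prove that
it has a limit after division by $k^{3/2}$. The conjecture for $d=4,5$ remains
open. The estimate \eqref{e-decay} is not known there, and our proof of
Lemma \ref{l-hit} needs $a<1$.

\section{Proof of Proposition \ref{p-main}}\label{s-prop}

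We need three lemmas. The first provides closed barriers, and the other two
provide open paths.

\begin{lem}\label{l-barrier}
For each $\delta\in(0,1)$ there is a $c(\delta)>0$ with the following property.
For every axis-parallel cube $Q\subset\R^3$, with probability at least $c(\delta)$
no lattice point $y\in Q$ is connected to a vertex at distance at least
$\delta\ell(Q)$ from $y$.
\end{lem}

\noindent{\it Proof.}
By \eqref{e-decay} there is an integer $M$ such that $W(r,Mr)\le1/2$ for all
$r\ge1$. Put $r=\lfloor\delta\ell(Q)/(M+1)\rfloor$. If $r=0$, the number of
lattice points in $Q$ is bounded in terms of $\delta$, and we close all edges at
these points. Otherwise cover $Q\cap\Z^3$ by boxes $\Lambda(x;r)$, $x\in\Z^3$,
whose number $m$ is bounded in terms of $\delta$. By FKG, with probability at
least $2^{-m}$ none of these boxes is connected to the corresponding set
$x+\partial\Lambda(Mr)$. This implies the event in the lemma. \qed

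\medskip
Put $K=11+21K_0$. The next lemma is a two-set version of the second moment
estimate for marked paths in \cite[Section 2]{GLZ26}.

\begin{lem}\label{l-hit}
There is a $c_1>0$ such that the following holds for all $z\in\R^3$ and $r\ge30$.
If $S$ and $S'$ are connected subsets of $\Z^3$ which both have diameter at least
$r$ and both meet $\Lambda(z;10r)$, then
\[
\P\big(S\lr S'\text{ in }\Lambda(z;Kr)\big)\ge c_1.
\]
\end{lem}

\noindent{\it Proof.}
Let $m=\lfloor r/30\rfloor$ and pick $x_0\in S\cap\Lambda(z;10r)$. The set $S'$
has a point within distance $20r$ of $x_0$, and a point at distance at least
$r/2\ge11m$ from $x_0$. As it is connected, it contains a point $y_0$ with
$11m\le|y_0-x_0|\le20r$. Similarly we can choose $x_i\in S$ and $y_i\in S'$ with
$|x_i-x_0|=|y_i-y_0|=i$ for $1\le i\le m$. Then
\[
|x_i-x_j|\ge|i-j|,\qquad|y_i-y_j|\ge|i-j|,\qquad9m\le|x_i-y_j|\le21r.
\]
Let $X$ be the number of pairs $(i,j)\in\{0,\dots,m\}^2$ for which $x_i\lr y_j$ in
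$\Lambda(z;Kr)$. By \eqref{e-two} and \eqref{e-arm},
\begin{equation}\label{e-first}
\E X\ge c\,m^2\pi(m)^2.
\end{equation}

Let $H_x$ be the event $\{x\lr x+\partial\Lambda(4m)\}$. Put
$Y=\sum_i\mathbf 1_{H_{x_i}}$ and $Y'=\sum_j\mathbf 1_{H_{y_j}}$. Then
$X\le YY'$. The variables $Y$ and $Y'$ are independent, since they depend on the
disjoint boxes $\Lambda(x_0;5m)$ and $\Lambda(y_0;5m)$.

Suppose that $h=|x-x'|\in[1,2m]$. On $H_x\cap H_{x'}$, each of $x$ and $x'$ has an
open arm to distance $\lfloor h/3\rfloor$, and $\Lambda(x;2h)$ is connected to
$x+\partial\Lambda(4m)$. These three events depend on disjoint sets of edges. So,
by \eqref{e-arm},
\[
\P(H_x\cap H_{x'})\le\pi(\lfloor h/3\rfloor)^2\,W(2h,4m)\le C\pi(h)\pi(m).
\]
The final bound also holds for $h=0$. Since $a<1$, \eqref{e-arm} gives
$\sum_{h=0}^m\pi(h)\le Cm\pi(m)$. Hence
\[
\E Y^2\le C\pi(m)\sum_{i,j=0}^m\pi(|i-j|)\le Cm^2\pi(m)^2,
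\]
and likewise for $Y'$. Thus $\E X^2\le Cm^4\pi(m)^4$. The lemma follows from
\eqref{e-first} and $\P(X>0)\ge(\E X)^2/\E X^2$. \qed

\medskip
We now fix
\[
\ep=\frac1{200K},\qquad s_0=\frac{30}{\ep}.
\]
Let $s$ be a size function, and write $Q_y$ for the cell containing $y$. To a
chain $Q_1,\dots,Q_h$ we associate a polygonal curve $\zeta$. For each $i<h$ it
goes from the centre of $Q_i$ to the centre of the square shared by $Q_i$ and
$Q_{i+1}$, and from there to the centre of $Q_{i+1}$. The {\it tube} of the chain
is
\[
U=\bigcup_{z\in\zeta}\Lambda\big(z;s(z)/200\big).
\]

\begin{lem}\label{l-tube}
Let $U$ be the tube of a chain $Q_1,\dots,Q_h$ with $h\ge2$.
\begin{itemize}
\item[(i)] For each $y\in U$, the box $\Lambda(y;\ell(Q_y)/200)$ is contained in
$Q_1\cup\dots\cup Q_h$.
\item[(ii)] With probability at least $e^{-Ch}$ there is an open path in $U$ from
$Q_1$ to $Q_h$.
\end{itemize}
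\end{lem}

\noindent{\it Proof.}
(i) Let $Q,Q'$ be consecutive cells of the chain, in either order. Let $\sigma$ be
the side length of their common square and $w$ its centre. By \eqref{e-cell},
$\sigma\ge\ell(Q)/4$. Consider a point $z$ on the segment from the centre of $Q$
to $w$. It has distance at least $\sigma/2$ from the five faces of $Q$ which do
not contain $w$. Its distance from the sixth face equals $|z-w|$.

If $|z-w|\ge\sigma/4$, the open cube $\{y:|y-z|<\sigma/4\}$ therefore lies in $Q$.
Otherwise it lies in $\{y:|y-w|<\sigma/2\}\subset Q\cup Q'$. Since
$s(z)\le4\ell(Q)\le16\sigma$, we conclude that for every $z\in\zeta$ the cube
$\{y:|y-z|<s(z)/64\}$ is contained in the union of the chain. If
$|y-z|\le s(z)/200$, then $\ell(Q_y)\le s(y)\le2s(z)$. As $3/200<1/64$, this
proves (i).

\smallskip
(ii) Give $\zeta$ the length element $|dz|/s(z)$. By \eqref{e-cell} its total
length is at most $h$. Cut it into $m\le1+2h/\ep$ arcs of length at most $\ep/2$,
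with successive endpoints $z_0,\dots,z_m$. Put
\[
r_i=\ep s(z_i)\ge30,\qquad B_i=\Lambda(z_i;r_i).
\]
A curve from $z_i$ to distance $r_i$ has length at least $\ep/(1+\ep)>\ep/2$.
So $|z_{i+1}-z_i|\le r_i$, and hence $|r_{i+1}-r_i|\le\ep r_i$. Also,
$B_0\subset Q_1$, $B_m\subset Q_h$, $\Lambda(z_i;Kr_i)\subset U$, and $B_i$ has
diameter at least $2r_i-2\ge1.9\,r_i$.

Fix $i<m$, and let $S$ be any connected set which contains $B_0$ and meets $B_i$.
Its diameter $\Delta$ satisfies $\Delta\ge1.9\,r_0$ and
\[
r_i\le r_0+\ep|z_i-z_0|\le r_0+\ep(r_i+r_0+\Delta).
\]
Since $\ep\le1/200$, it follows that $\Delta\ge r_i$. We may thus apply
Lemma \ref{l-hit} with $z=z_i$, $r=r_i$ and $S'=B_{i+1}$, and get
\begin{equation}\label{e-step}
\P(S\lr B_{i+1}\text{ in }U)\ge c_1.
\end{equation}
We claim that
\begin{equation}\label{e-rec}
\P(B_0\lr B_{i+1}\text{ in }U)\ge\frac{c_1}3\,\P(B_0\lr B_i\text{ in }U).
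\end{equation}
This is trivial if $B_{i+1}$ meets $B_0$. If $B_i$ meets $B_0$, it follows from
\eqref{e-step} with $S=B_0$. In the remaining case, contract $B_0$ to a single
vertex $o$ in the graph induced by $U$. For every path $\gamma$ from $o$ to $B_i$,
the set $S$ formed by $B_0$ and the other vertices of $\gamma$ satisfies
\eqref{e-step}. So Lemma \ref{l-feng} gives
\[
\P(o\lr B_{i+1}\mid o\lr B_i)\ge1-(1-c_1)^{1/3}\ge c_1/3.
\]
This proves \eqref{e-rec}. Iterating it, we obtain
$\P(B_0\lr B_m\text{ in }U)\ge(c_1/3)^m\ge e^{-Ch}$. \qed

\subsection{Completion of the proof of Proposition \ref{p-main}}

{\it Part (a).} We first show that every path in $D$ from $A$ to $B$ meets at
least $T/2$ cells. For $h\in[0,T)$, the last vertex $y$ of the path with
$\varphi(y)\le h$ has $\varphi(y)>h-1$. So $h\in[\mu(Q_y),\mu(Q_y)+2]$, where
$\mu(Q)=\min_{Q\cap D}\varphi$. These intervals of length $2$, one for each cell
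met, therefore cover $[0,T)$.

For $Q\in\cC$, let $X_Q$ be the maximal number of edge-disjoint open paths in
$Q^+$ which start in $Q$ and end at distance at least $\ell(Q)/10$ from their own
starting point. By \eqref{e-sep}, an open path from $A$ to $B$ which meets $Q$ is
not contained in $Q^+$. Since $\ell(Q)\ge s_0/4\ge40$, it has a subpath of the
kind just described. Hence
\begin{equation}\label{e-sum}
\sum_{Q\in\cC}X_Q\ge\Phi\,T/2.
\end{equation}
Lemma \ref{l-barrier} and the BK inequality give $\P(X_Q\ge j)\le(1-c)^j$ for all
$j\geq 1$.

If $Q^+$ meets $(Q')^+$, then \eqref{e-cell} and the Lipschitz property of $s$
give $\ell(Q)\le4\ell(Q')+(\ell(Q)+\ell(Q'))/8$. So $\ell(Q)\le5\ell(Q')$, and
symmetrically $\ell(Q')\le5\ell(Q)$. Comparing volumes, we see that for each $Q$
the number of such $Q'$ is at most an absolute constant. We can therefore split
$\cC$ into $q$ classes, with $q$ an absolute constant, so that the variables $X_Q$
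within each class are independent. Choose an absolute constant $\lambda>0$ such
that $\E e^{q\lambda X_Q}\le e$ for all $Q$. H\"older's inequality over the $q$
classes gives
\[
\E\exp\Big(\lambda\sum_{Q\in\cC}X_Q\Big)\le e^{|\cC|}.
\]
By \eqref{e-sum} and Markov's inequality,
$\P(\Phi\ge k)\le\exp(|\cC|-\lambda kT/2)$.

\medskip\noindent
{\it Part (b).} Since $A$ and $B$ are disjoint, a crossing chain has at least two
cells. Let $U_1,\dots,U_k$ be the tubes of the given chains. They are disjoint, by
Lemma \ref{l-tube}(i). Consider the finite set of all $k$-tuples
$\gamma=(\gamma_1,\dots,\gamma_k)$ in which $\gamma_j$ is a self-avoiding path in
$D\cap U_j$ from $A$ to $B$, and fix an ordering of this set. Let $O_\gamma$ be
the event that $\gamma$ is the first tuple all of whose edges are open. These
events are disjoint. The chains are crossing and have at most $|\cC|$ cells in
total, so Lemma \ref{l-tube} and independence give
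\begin{equation}\label{e-open}
\sum_\gamma\P(O_\gamma)\ge e^{-C|\cC|}.
\end{equation}

Let $Z_\gamma$ be the event that, once the edges of $\gamma$ are deleted, no
vertex $y\in D$ is connected to a vertex at distance at least $\ell(Q_y)/200$ from
$y$. By Lemma \ref{l-barrier} and FKG, $\P(Z_\gamma)\ge c^{|\cC|}$. Condition on
all edges of $\gamma$ being open. The other edges still have the product law, and
both $O_\gamma$ and $Z_\gamma$ are now decreasing events in those edges. Moreover,
the conditioning does not change the probability of $Z_\gamma$. So FKG gives
\begin{equation}\label{e-closed}
\P(O_\gamma\cap Z_\gamma)\ge c^{|\cC|}\,\P(O_\gamma).
\end{equation}

It remains to check that $N=k$ on $O_\gamma\cap Z_\gamma$. Suppose that some
$\gamma_j$ is connected to another path of the tuple. A shortest open path from
$\gamma_j$ to the union of the other paths uses no edge of $\gamma$. It starts at
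a vertex $y\in D\cap U_j$ and ends outside the cells of the $j$th chain. By
Lemma \ref{l-tube}(i) it reaches distance more than $\ell(Q_y)/200$ from $y$,
which contradicts $Z_\gamma$. So $\gamma_1,\dots,\gamma_k$ lie in distinct
clusters.

Any other cluster in $D$ uses no edge of $\gamma$. If it contains a vertex
$y\in A$, then on $Z_\gamma$ it lies in $Q_y^+$, and by \eqref{e-sep} it misses
$B$. Thus $N=k$. Summing \eqref{e-closed} over $\gamma$ and using \eqref{e-open}
completes the proof. \qed

\section{Proof of Theorem \ref{t-cap}}\label{s-cap}

We use a discrete form of the classical duality between potentials with gradient
in $L^3$ and flows in $L^{3/2}$. Let $u:G\to[0,1]$ minimize
$\sum_{\{x,y\}}|u(x)-u(y)|^3$ among all real functions equal to $0$ on $E$ and $1$
on $F$. The sum is over the edges of $G$. Let $\kappa>0$ be the minimum. For
neighbours $x,y\in G$ put
\[
f(x,y)=\frac{|u(y)-u(x)|\,(u(y)-u(x))}{\kappa},
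\]
and put $f(x,y)=0$ if $x$ or $y$ is not in $G$. By minimality, $f$ has zero
divergence outside $E\cup F$. Since $\sum_{\{x,y\}}f(x,y)(u(y)-u(x))=1$, summation
by parts shows that the net flow of $f$ from $E$ to $F$ is $1$. For $0\le h<1$,
the flow from $\{u\le h\}$ to $\{u>h\}$ is thus $1$, and it is a sum of positive
terms. Hence $|f|\le1$.

For $x\in G$, let $\rho_x$ be the sum of $|u(y)-u(y')|$ over the edges $\{y,y'\}$
of $G$ with both endpoints in $\Lambda(x;1)$. There are at most $54$ such edges,
so
\begin{equation}\label{e-rho}
\sum_{x\in G}\rho_x^3\le C\kappa,\qquad\rho_x\le54\sqrt\kappa,\qquad
|f(x,y)|\le\rho_x^2/\kappa.
\end{equation}
Since $\Omega$ is open, every cube $I_x$ which meets $\Omega$ has $x\in G$.
For $z\in\Omega$ let $\rho(z)=\min\{\rho_x:z\in I_x\}$. Let $\psi(z)$ be the
infimum of $\int_\zeta\rho$, with respect to Euclidean arc length, over the
rectifiable curves $\zeta$ in $\Omega$ from $\bigcup_{x\in E}I_x$ to $z$.

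\begin{lem}\label{l-cap}
We have $\psi\ge1/2$ on $\Omega\cap I_x$ for every $x\in F$. Moreover,
$c\kappa\le\capa\le C\kappa$.
\end{lem}

\noindent{\it Proof.}
Consider an arc in $\Omega$ of length in $[1/2,1)$. The points $x$ for which $I_x$
meets the arc form a connected subset of $G$ of diameter at most $1$. So
$|u(x)-u(x')|\le\rho_{x''}$ for any three of these points. The integral of $\rho$
along the arc is therefore at least $|u(x)-u(x')|/2$ for any two of them. A curve
from a cube of $E$ to a cube of $F$ has length at least $1$, and can be cut into
such arcs. Summing over the arcs proves the first assertion.

The function $\min(1,2\psi)$ is thus admissible in the definition of $\capa$. Its
gradient has norm at most $2\rho$ almost everywhere, so $\capa\le C\kappa$ by
\eqref{e-rho}. Conversely, let $v$ be admissible and let $\bar v(x)$ be its
average over $I_x$. For neighbours $x,y\in G$, integration along segments parallel
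to $y-x$ and H\"older's inequality give
\[
|\bar v(x)-\bar v(y)|^3\le\Big(\int_{I_x\cup I_y}\|\nabla v\|\Big)^3
\le4\int_{I_x\cup I_y}\|\nabla v\|^3.
\]
Summing over the edges yields $\kappa\le24\capa$. \qed

\subsection{Completion of the proof of Theorem \ref{t-cap}}

By Lemma \ref{l-cap} we may replace $\capa$ by $\kappa$. Call
$P_x=n(x+[0,1)^3)$ the {\it block} of $x\in G$. For a parameter $\theta\in(0,3]$
define
\[
t=\theta\sqrt{k/\kappa},\qquad w_x=\frac n{2+t\rho_x},\qquad
s(z)=\min\Big\{\frac n2,\ \min_{x\in G}\big(w_x+\dist(z,P_x)\big)\Big\}.
\]
By \eqref{e-rho}, $w_x\ge n/(2+162\sqrt k)$. So $s$ is a size function when
$n\ge164s_0\sqrt k$. All its cells have side at most $n/2$, and each block is a
union of cells. The cells in $P_x$ have side at most $w_x$. Let $\cC$ be the
family of all cells contained in blocks. Since $E_n$ and $F_n$ are at distance
more than $n$, \eqref{e-sep} holds.

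At a point $z$ in a block, $s(z)=w_x+\dist(z,P_x)$ for some $x\in G$ with
$\dist(z,P_x)\le n/2$. So \eqref{e-count} and \eqref{e-rho} give
\begin{equation}\label{e-vol}
|\cC|\le64\sum_{x\in G}\frac{(2n)^3}{w_x^3}\le C|G|+Ct^3\kappa
=C|G|+C\theta^3\frac{k^{3/2}}{\sqrt\kappa}.
\end{equation}

\smallskip\noindent
{\it Upper bound.} For $y\in G_n$ let
\[
\varphi(y)=\frac t2\,\psi\Big(\frac{y+(\frac12,\frac12,\frac12)}n\Big).
\]
This function vanishes on $E_n$, and by Lemma \ref{l-cap} it is at least $T=t/4$
on $F_n$. We bound its increments by integrating $\rho$ along straight segments.
Within a cell of $P_x$ it varies by at most $\frac t2\rho_x\sqrt3\,w_x/n\le1$.
Across an edge it varies by at most $\frac t{2n}\max_x\rho_x\le1$. So
Proposition \ref{p-main}(a) and \eqref{e-vol} give
\[
\P(\Phi\ge k)\le\exp\Big(C|G|+(C\theta^3-c\theta)\frac{k^{3/2}}{\sqrt\kappa}\Big).
\]
Taking $\theta$ to be a small absolute constant proves the upper bound.

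\smallskip\noindent
{\it Lower bound.} Take $\theta=3$, and let $e_1,e_2,e_3$ be the coordinate
vectors. Define a field $J$ on each block $P_x$ as follows. Its $i$th component is
the affine function of $z_i$ which equals $kf(x-e_i,x)/n^2$ at $z_i=nx_i$, and
$kf(x,x+e_i)/n^2$ at $z_i=n(x_i+1)$. The normal component of $J$ is continuous
across the faces between blocks, and vanishes on the boundary of their union.
Its divergence on $P_x$ is $kn^{-3}\sum_yf(x,y)$.

Let $g(Q,Q')$ be the flux of $J$ from $Q$ to $Q'$. Let $\cA$ and $\cB$ consist of
the cells in the blocks of $E$ and of $F$, respectively. Then $g$ has zero
divergence outside $\cA\cup\cB$ and net flow $k$ out of $\cA$. For a cell
$Q\subset P_x$, \eqref{e-rho} gives
\[
\sum_{Q'}|g(Q,Q')|\le6w_x^2\,\frac{k\rho_x^2}{\kappa n^2}
\le\frac{6k}{\kappa t^2}=\frac23.
\]
By Observation \ref{o-flow}, $\cC$ contains $k$ disjoint chains from $\cA$ to
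$\cB$. All lattice points in their cells belong to $G_n$, so these chains are
crossing. Proposition \ref{p-main}(b) and \eqref{e-vol} now give the lower
bound. \qed

\end{document}
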